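\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\real{{\mathbb R}}
\def\integer{{\mathbb Z}}
\def\PP{{\mathbb P}}
\def\EE{{\mathbb E}}
\def\Id{\mathrm{Id}}
\def\AA{{\mathcal A}}
\def\BB{{\mathcal B}}
\def\CC{{\mathcal C}}
\def\GG{{\mathcal G}}
\def\HH{{\mathcal H}}
\def\RR{{\mathcal R}}

\begin{document}
\title[Dolgopyat's bounds without the Federer property]
{Dolgopyat's bounds for Gibbs weights in any dimension, without the Federer property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Dolgopyat's bounds for H\"older weights and $C^1$ roofs over $C^1$ expanding maps with countably many branches, in any dimension. No conformality, distortion, separation or doubling assumption is made. The weights must satisfy an integrability condition, which we show to be sharp on the interval.
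\end{abstract}

\maketitle

\section{Statement of results}

Let $X$ be a connected $d$-dimensional Riemannian manifold without boundary, of finite diameter for its length metric, for instance $(0,1)$ or a bounded convex domain. Let $\HH$ be a finite or countable family of injective $C^1$ maps $h:X\to X$ with invertible derivatives. Their images may overlap. Write $\HH_n$ for the set of words $w=h_n\circ\dots\circ h_1$. Each $h\in\HH$ carries a $C^1$ function $r_h:X\to\real$ and a weight $g_h:X\to(0,\infty)$. Fix $0<\alpha\le1$, and let $|\cdot|_\alpha$ be the H\"older seminorm. We assume that for some $K$, $\rho<1$ and $\sigma_0>0$,
\begin{equation}\label{hyp}
\begin{gathered}
\|Dw\|\le K\rho^n\quad(w\in\HH_n),\qquad \|Dr_h\|\le K,\qquad |\log g_h|_\alpha\le K\quad(h\in\HH),\\
\sum_{h\in\HH}\sup g_he^{\sigma_0|r_h|}<\infty .
\end{gathered}
\end{equation}
The main example is the family of inverse branches of an expanding map $T$, with $r_h=r\circ h$ and $g_h=g\circ h$. For $s=\sigma+it$ with $|\sigma|\le\sigma_0$, put
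$$
L_sf=\sum_{h\in\HH}g_h\,e^{-sr_h}\,f\circ h,\qquad
\|f\|_{\alpha,t}=\sup|f|+|t|^{-\alpha}|f|_\alpha .
$$
By the classical cone argument (see \cite{Li}), $L_0$ has an eigenfunction $f_0>0$ with $|\log f_0|_\alpha<\infty$. We scale the weights so that $L_0f_0=f_0$.

For $w=h_n\circ\dots\circ h_1$, set $r_w=\sum_jr_{h_j}\circ h_{j-1}\circ\dots\circ h_1$. If $\xi=(h_1,h_2,\dots)$ is an infinite word, the forms $Dr_{h_n\circ\dots\circ h_1}$ converge uniformly, at rate $\rho^n$, to the differential of a $C^1$ function $\varphi_\xi$. Let
$$
E(x)=\operatorname{span}\{D\varphi_\xi(x)-D\varphi_{\xi'}(x)\ :\ \xi,\xi'\in\HH^{\mathbb N}\}.
$$
The limit set $\Lambda$ consists of the points of $X$ whose every neighbourhood contains $w(X)$ for some word $w$. Our nonintegrability condition is:

\smallskip
\noindent{\it (NI)} There is $x\in\Lambda$ such that either (a) $x$ is interior to $\Lambda$ and $E(x)\ne0$, or (b) $\dim E(x)=d$ and $\Lambda\neq\{x\}$.
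\smallskip

If $\bigcup_hh(X)$ is dense, then $\Lambda=X$. In this case {\it (NI)} just says that the roof is not cohomologous to a locally constant function: no $C^1$ function $\varphi$ with bounded derivative makes every $r_h+\varphi\circ h-\varphi$ constant. In particular it follows from the condition {\it UNI} of \cite{BV}. Finally, we consider two integrability conditions:

\smallskip
\noindent{\it (V)} $L_0$ is bounded on $L^p(X,\mathrm{vol})$ for some $1<p<\infty$.

\noindent{\it (V$'$)} $\sum_h\sup g_h\cdot\log\ell_h<\infty$, where $\ell_h=\max(1,\sup\|(Dh)^{-1}\|)$.
\smallskip

Both hold if $\sum_h\ell_h^\epsilon\sup g_h<\infty$ for some $\epsilon>0$, in particular if $\HH$ is finite and the $\ell_h$ are finite. When the images $h(X)$ are disjoint, changing variables in the dual operator shows that {\it (V)} is equivalent to
\begin{equation}\label{Vexp}
\sup_X\sum_{h\in\HH}g_h\Big(\frac{g_h}{|\det Dh|}\Big)^{\epsilon}<\infty\quad\text{for some }\epsilon>0 .
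\end{equation}

\begin{theorem}\label{T1}
Assume {\it (NI)} and {\it (V)}. If $d\ge3$, assume also {\it (V$'$)}. Then for every $t_0>0$ there are $A$, $\sigma_1>0$ and $\gamma<1$ such that
$$
\|L_s^n\|_{\alpha,t}\le\gamma^n\qquad\text{for all }|\sigma|\le\sigma_1,\ |t|\ge t_0,\ n\ge A\log(2+|t|).
$$
\end{theorem}

Baladi and Vall\'ee \cite{BV}, extending Dolgopyat \cite{Do}, proved this for $C^2$ interval maps with $g_h=|h'|$ and $\alpha=1$. There \eqref{Vexp} is trivial. In \cite[Remark 2.1]{BV} they expected an extension to suitable other weights, and Theorem~\ref{T1} provides it. If $d=1$ and $r=\log|T'|$, as for the Gauss map, {\it (V)} follows from \eqref{hyp}, so no further condition on $g$ is needed.

The theorem of \cite{BV} was carried to higher dimension by Avila, Gou\"ezel and Yoccoz \cite{AGY}, and to $C^{1+\alpha}$ maps in \cite{AM, BW}, always for the absolutely continuous measure. The results we know for other Gibbs measures need control of the geometry of the measure or of the cylinders. Naud \cite{Na} and Daltro and Varandas \cite{DV1, DV2} work in dimension one. Stoyanov \cite{St} assumes regular distortion along unstable manifolds. Li and Pan \cite{LP} treat infinitely many conformal branches and a doubling measure. Gou\"ezel \cite{Go} assumes a weak Federer property, which he obtains for Gibbs measures of conformal expanding maps and considers unlikely to hold in general. Finite overlapping systems on the line with constant weights are treated in \cite{ARW, BS}, and Gibbs weights are raised there as a problem \cite[Section 1.1]{BS}; case (b) of {\it (NI)} covers them. Anosov flows with non-smooth foliations, as in \cite{TZ}, lie outside our setting.

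For smooth expanding maps we get a complete dichotomy.

\begin{corollary}\label{C2}
Let $T$ be a $C^1$ expanding map of a closed connected manifold, let $r$ be $C^1$, and let $g>0$ be $\alpha$-H\"older. Put $L_sf(x)=\sum_{Ty=x}g(y)e^{-sr(y)}f(y)$, with $g$ scaled so that $L_0$ has spectral radius $1$. The conclusion of Theorem~\ref{T1} holds if and only if $r$ is not of the form $\varphi\circ T-\varphi+\mathrm{const}$ with $\varphi\in C^1$.
\end{corollary}

One would like to drop {\it (V)} altogether. This is impossible, already for the maps of \cite{BV}. Let $(\lambda_a)_{a\ge1}$ and $(g_a)_{a\ge1}$ be positive probability vectors. To each enumeration of the indices, associate the piecewise affine map of $[0,1]$ with increasing full branches whose successive intervals have lengths $\lambda_a$. Give the branch $a$ the constant weight $g_a$.

\begin{theorem}\label{T3}
The conclusion of Theorem~\ref{T1} holds for every enumeration and every roof satisfying \eqref{hyp} and {\it UNI} if and only if
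$\sum_ag_a(g_a/\lambda_a)^\epsilon<\infty$ for some $\epsilon>0$.
When this fails, there is a counterexample with $\sigma=0$ and a bounded, positive, piecewise $C^\infty$ roof.
\end{theorem}

Bounds like those of Theorem~\ref{T1} are the input of the Laplace transform proof of exponential decay of correlations for the suspension semi-flow; see \cite[Section 4]{P} and \cite{AGY, AM}. We do not repeat that step.

\begin{remark}
Condition {\it (V$'$)} is used only in Lemma~\ref{normal}(ii), when the rank of $E$ lies strictly between $1$ and $d$. We do not know whether it is needed there. Because of it, Theorem~\ref{T1} does not contain every case of \cite{AGY} with $d\ge3$.
\end{remark}

\section{Proof of Theorem \ref{T1}}

Like Dolgopyat, we dominate the iterates by positive functions which are damped wherever cancellation occurs. The Federer property is normally used to show that the damped region carries a fixed share of the measure at scale $1/|t|$. We replace that step by a counting argument. Transversally to the kernel of $E$, the region without cancellation consists of tiny, well separated clusters (Lemma~\ref{res}). A random backward orbit is exponentially unlikely to stay in such sets, because it has positive entropy and there are only polynomially many clusters (Lemma~\ref{thin}). To arrange the geometry we first induce, and we undo the inducing by operator renewal, in the manner of \cite{Sa, Go}.

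\medskip
{\bf Preliminary steps}
\smallskip

Put $b=2+|t|$ and $\|f\|=\sup|f|+|f|_\alpha$. The constants $C,c>0$ depend on the system, on $t_0$, and on the chart and the branch $h_*$ chosen below, but on no other parameter.

Replacing $g_h$ by $p_h=g_h\,(f_0\circ h)/f_0$ conjugates $L_s$ and preserves all assumptions. So we work with weights satisfying $\sum_hp_h=1$. Let $p_w$ be the product of the weights along a word $w$, and let $\bar p_w=\sup p_w$. By \eqref{hyp},
\begin{equation}\label{dist}
|\log p_w|_\alpha\le C,\qquad \bar p_w\le C\inf p_w,\qquad\|Dr_w\|\le C .
\end{equation}
Estimating term by term gives the Lasota--Yorke inequality
\begin{equation}\label{LY}
\|L_s^nf\|\le C\sup(L_\sigma^n1)\,\big(b\sup|f|+\rho^{\alpha n}|f|_\alpha\big).
\end{equation}
It also holds if $L_s^n$ on the left is replaced by the sum over a subset of $\HH_n$.

\begin{lemma}\label{red}{\bf (Reduction)}
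It suffices to find, for each $t_0>0$, constants $A$ and $\gamma<1$ with
\begin{equation}\label{goal}
\sup|L_{it}^nf|\le b^A\gamma^n\|f\|\qquad(|t|\ge t_0,\ n\ge0).
\end{equation}
\end{lemma}

\begin{proof}
Apply \eqref{LY} to $L_{it}^n(L_{it}^nf)$. With \eqref{goal} this gives $\|L_{it}^n\|\le b^A\gamma^n$, for new $A$ and $\gamma<1$. We use this for $|t|\ge t_0/2$. Given $|t|\ge t_0$, consider the disc of centre $it$ and radius $\min(1,\sigma_0,t_0/2)$. The function $s\mapsto\log\|L_s^n\|$ is subharmonic there, and at most $\log(Cb)+Cn$ by \eqref{LY}. On the vertical diameter it is at most $A\log(2b)+n\log\gamma$. The harmonic measure of this diameter in a half-disc, seen from $\sigma+it$, tends to $1$ as $\sigma\to0$. Hence $\|L_s^n\|\le b^{A'}\gamma^{n/2}$ for small $|\sigma|$. The norms $\|\cdot\|$ and $\|\cdot\|_{\alpha,t}$ agree up to a factor $Cb$, and the theorem follows.
\end{proof}

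In case (a) of {\it (NI)}, let $x_*$ maximise $\dim E$ on the interior of $\Lambda$. In case (b), let $x_*$ be the given point. Set $k=\dim E(x_*)\ge1$. Choose $\xi_0,\dots,\xi_k$ so that the functions $y_i=\varphi_{\xi_i}-\varphi_{\xi_0}+\mathrm{const}$, $1\le i\le k$, vanish at $x_*$ and have independent differentials there. Complete them to $C^1$ coordinates $(y,z)\in\real^k\times\real^{d-k}$ centred at $x_*$.

Let $Q=Y\times Z$ be a product of closed balls centred at $0$, of diameters at most $1$. We take it so small that $2Q$ lies in the chart and, in case (a), in the interior of $\Lambda$. On $2Q$ the space $E$ is spanned by the $dy_i$. Thus {\it every difference $\varphi_\xi-\varphi_{\xi'}$ depends only on $y$ on $2Q$.}

Some word $h_*$ maps $X$ into $Q$. By precomposing, we can make its length $n_1$ as large as we like. We replace $\HH$ by $\HH_{n_1}$, so that $h_*$ is a letter. This preserves $\Lambda$, the $\varphi_\xi$ and the assumptions. It is harmless for \eqref{goal}, since $L_{it}$ does not increase the sup norm. Write $L_{it}=\AA_t+\BB_t$, where $\AA_t$ is the term of $h_*$.

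Let $\GG$ be the set of words $h=h_*\circ h_j\circ\dots\circ h_1$ with $j\ge0$ and all $h_i\ne h_*$, and put $|h|=j+1$. Let $\GG_m$ be the set of compositions of $m$ elements of $\GG$. These are the words whose outermost letter is $h_*$ and which contain $h_*$ exactly $m$ times. Since $\inf p_{h_*}>0$, we have $\sum_{h\in\GG}p_h=1$. Each $h\in\GG$ maps $X$ into $Q$. For large $n_1$ it satisfies $\|Dh\|\le1/4$ on $2Q$, in our coordinates.

Let $w\xi$ be the infinite word which runs through $w$ and then through $\xi$, so that $\varphi_{w\xi}=r_w+\varphi_\xi\circ w+\mathrm{const}$. Put $\varphi=\varphi_{\xi_0}$. For $w\in\GG_m$ we get
$$
y_i\circ w=\varphi_{w\xi_i}-\varphi_{w\xi_0}+\mathrm{const},\qquad
\tilde r_w:=r_w+\varphi\circ w-\varphi=\varphi_{w\xi_0}-\varphi_{\xi_0}+\mathrm{const}.
$$
So on $2Q$ the function $\tilde r_w$ depends only on $y$, and the first component of $w(y,z)$ is a function $F_w(y)$. As $Dw$ is block triangular, $DF_w$ is invertible.

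\begin{lemma}\label{normal}{\bf (The quotient system)}
\begin{enumerate}
\item[(i)] There are $q<\infty$ and $M\ge1$ such that, for all $N$, the operator $S_Nu=\sum_{w\in\GG_N}\bar p_w\,u\circ F_w$ has norm at most $CM^N$ on $L^q(Y)$.
\item[(ii)] There are $\tau_h\in(0,1]$, $h\in\GG$, with $\sum_h\bar p_h\log(1/\tau_h)<\infty$, such that $F_h$ is injective on every subset of $Y$ of diameter at most $\tau_h$.
\item[(iii)] For every $\tau>0$ there are $n$ and $w',w''\in\GG_n$ such that $F_{w'}(Y)$ and $F_{w''}(Y)$ are disjoint and their union has diameter at most $\tau$.
\item[(iv)] For every large $m$ there are $w_0,\dots,w_k\in\GG_m$ such that the map $\Theta=(\tilde r_{w_i}-\tilde r_{w_0})_{1\le i\le k}$ satisfies $\|D\Theta-\Id\|\le1/2$ on $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have $\BB_01\le1-c$. For $q\ge p$ and $f\ge0$, Jensen's inequality gives
$$
(\BB_0f)^q\le(1-c)^{q-p}\big(\BB_0f^{q/p}\big)^p .
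$$
By {\it (V)}, $\BB_0$ has norm less than $1$ on $L^q(X)$ for large $q$. In the same way $\AA_0$ is bounded on $L^q(X)$. So the operator
$$
Rf=\sum_{j\ge0}\BB_0^j\AA_0f=\sum_{h\in\GG}p_h\,f\circ h
$$
is bounded on $L^q(X)$. Apply $R^N$ to the function equal to $|u(y)|$ on $Q$ and to $0$ elsewhere, and use \eqref{dist}.

(ii) If $k=d$ then $F_h=h$ is injective. If $k=1$ then $F_h$ is strictly monotone. In both cases take $\tau_h=1$.

Otherwise $d\ge3$. Define $\ell_h$ for $h\in\GG$ as in {\it (V$'$)}, and put $\tau_h=c/\ell_h$. Suppose that $F_h(y)=F_h(y')$ and $|y-y'|\le\tau_h$. The segment from $h(y,0)$ to $h(y',0)$ lies in $\{F_h(y)\}\times Z$ and has length at most $\tau_h$. If $c$ is small, it lifts under $h$ to a path from $(y,0)$ which is too short to leave $2Q$. Since $h$ is injective, this path ends at $(y',0)$. The local diffeomorphism $F_h$ is constant along it, so $y=y'$.

Next, $\log\ell_h$ is at most the sum of the same quantities over the letters of $h$. Choose $h\in\GG$ with probability $p_h(x)$. It has an $i$-th letter with probability at most $(1-c)^{i-1}$. Given the previous letters, the mean contribution of that letter is bounded, by {\it (V$'$)}. Hence $\sum_hp_h(x)\log\ell_h<\infty$, and \eqref{dist} concludes.

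(iii) There are $x',x''\in\Lambda$ and $j\ge1$ such that the $y$-coordinates of $h_*^j(x')$ and $h_*^j(x'')$ are distinct and within $\tau/2$. In case (a) this holds because $h_*(\operatorname{int}\Lambda)$ is open. In case (b), take any $x'\ne x''$ and $j$ large. Now take words mapping $X$ into very small neighbourhoods of $x'$ and $x''$, and follow them by $h_*^j$. Precompose one of them with a power of $h_*$ so that both contain $h_*$ equally often.

(iv) Fix a large $n$. For $m>n$, let $w_i$ consist of the first $n$ letters of $\xi_i$, followed by enough copies of $h_*$ to lie in $\GG_m$. Then $\|D\varphi_{w_i\xi_0}-D\varphi_{\xi_i}\|\le C\rho^n$, so $\|D\Theta-\Id\|\le C\rho^n$.
\end{proof}

\medskip
{\bf Backward orbits leave thin sets}
\smallskip

For $x\in Q$, let $\PP_x$ be the law of the Markov chain $x_0=x$, $x_j=h_j(x_{j-1})$, in which $h_j=h\in\GG$ with probability $p_h(x_{j-1})$. From now on $y_j\in Y$ denotes the first component of $x_j$.

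\begin{lemma}\label{disp}{\bf (Dispersion)}
There is $\kappa>0$ with the following property. For every $\beta>0$ and all large $N$, there is a finite set $W\subset\GG_N$ such that:
\begin{enumerate}
\item[(a)] $\PP_x(h_N\circ\dots\circ h_1\in W)\ge1-\beta$ for all $x\in Q$;
\item[(b)] each $F_w$, $w\in W$, is injective on sets of diameter at most $e^{-\beta N}$;
\item[(c)] $\sum\{\bar p_w: w\in W,\ y\in F_w(Y)\}\le Ce^{-\kappa N}$ for all $y\in Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $0<\tau\le1$ put $\nu(h)=\#\{l\ge0:2^l\tau_h<\tau\}$. By Lemma~\ref{normal}(ii) and dominated convergence, we can fix $\tau$ with $\sum_h\bar p_h\nu(h)\le1/4$. Consider the conditions
\begin{equation}\label{W}
\sum_{i=1}^N\nu(h_i)\le N/2,\qquad\min_{1\le i\le N}\tau_{h_i}\ge e^{-\beta N}.
\end{equation}
Given the past, $h_i=h$ has probability at most $\bar p_h$. So the $\nu(h_i)$ are stochastically dominated by i.i.d.\ variables of mean at most $1/4$, and the weak law of large numbers applies. The second condition fails with probability at most $N\sum\{\bar p_h:\log(1/\tau_h)>\beta N\}$, which tends to $0$. Thus \eqref{W} holds with probability tending to $1$, uniformly in $x$. As $\sum_{w\in\GG_N}\bar p_w<\infty$, a finite set $W$ of words satisfying \eqref{W} has property (a). Property (b) is then clear.

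Call $j\in\{0,\dots,N-1\}$ {\it admissible} if $2^{i-j-1}\tau_{h_i}\ge\tau$ for all $j<i\le N$. This depends only on the outer word $\hat w=h_N\circ\dots\circ h_{j+1}$. It implies that $F_{\hat w}$ is injective on sets of diameter at most $\tau$. The letter $h_i$ spoils at most $\nu(h_i)$ indices, so a word of $W$ has at least $N/2$ admissible indices.

Take $w',w''\in\GG_n$ from Lemma~\ref{normal}(iii). Fix $x$ and $y$, and reveal the letters in the order $h_N,h_{N-1},\dots$. A given outer word $\hat w$ has probability at most $\bar p_{\hat w}$. If $j\ge n$, the probability of seeing $\hat w$ and then $w'$ is at least $\inf p_{\hat w}\cdot\inf p_{w'}$. So, given $\hat w$, the next $n$ letters spell $w'$ with probability at least some $c_1>0$, by \eqref{dist}. The same holds for $w''$.

If $j$ is admissible, then $y$ lies outside one of the disjoint sets $F_{\hat w}F_{w'}(Y)$ and $F_{\hat w}F_{w''}(Y)$. Hence, with conditional probability at least $c_1$, the next $n$ letters force $y\notin F_w(Y)$. Make this test at the largest admissible $j\ge n$, then at the largest admissible index in $[n,j-n]$, and so on. A word of $W$ undergoes at least $N/(2n)-1$ tests. Therefore
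$$
\PP_x(w\in W,\ y\in F_w(Y))\le(1-c_1)^{N/(2n)-1}.
$$
Since $n$ and $c_1$ do not depend on $\beta$, this and \eqref{dist} give (c).
\end{proof}

Say that $\Gamma\subset Y$ is {\it $(\delta,\eta)$-thin} if no two of its points are at a distance lying in $(\eta\delta,\delta]$. For $\eta<1/4$, such a set splits into finitely many {\it clusters} of diameter at most $\eta\delta$. Points of different clusters are more than $\delta$ apart.

\begin{lemma}\label{thin}{\bf (Escape from thin sets)}
There are $N\ge1$ and $\eta,\theta>0$ such that, for all $0<\delta\le1$, all $(\delta,\eta)$-thin sets $\Gamma_0,\dots,\Gamma_n$ and all $x\in Q$,
$$
\PP_x\big(\#\{0\le i\le n:y_{iN}\notin\Gamma_i\}\le\theta n\big)\le C\delta^{-k}e^{-n}.
$$
\end{lemma}

\begin{proof}
Fix $0<\theta<1/3$ with
\begin{equation}\label{theta}
3\theta\log M<(1-3\theta)\kappa/(2q).
\end{equation}
Then fix $0<\beta\le\kappa/(2k)$ with $2\beta^\theta\le e^{-1}$. Let $N$ be large, let $W$ be given by Lemma~\ref{disp}, and let $\eta<1/4$ be small depending on $W$.

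For a bounded function $u\ge0$ on $Y$, put
$$
u^*(y)=\sup\{u(y'):y'\in Y,\ |y'-y|<\delta\},\qquad[u]=\|u^*\|_{L^q(Y)} .
$$
A ball of radius $\delta/2$ centred in $Y$ meets $Y$ in measure at least $c\delta^k$. Moreover $(S_Nu)^*\le S_N(u^*)$, because the $F_w$ are $1$-Lipschitz. So
\begin{equation}\label{loss}
\sup u\le C\delta^{-k}[u],\qquad[S_Nu]\le CM^N[u].
\end{equation}
For $(\delta,\eta)$-thin sets $\Gamma$ and $\Gamma'$, put $S'u=1_\Gamma\sum_{w\in W}\bar p_w(1_{\Gamma'}u)\circ F_w$. We claim that
\begin{equation}\label{gain}
[S'u]\le Ce^{-\kappa N/(2q)}[u].
\end{equation}

Let $P$ and $P'$ denote clusters of $\Gamma$ and $\Gamma'$. Cover $Y$ by at most $Ce^{k\beta N}$ compact cells of diameter at most $e^{-\beta N}$. On each cell, each $F_w$ with $w\in W$ is injective with invertible derivative. By compactness it multiplies distances there by at least some $c_W>0$. If $\eta<c_W$, points of one cell which $F_w$ maps into $P'$ cannot belong to different clusters of $\Gamma$. So $F_w(P)$ meets $P'$ for at most $Ce^{k\beta N}$ clusters $P$.

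Again by compactness, if $\eta$ is small, any subfamily of the finitely many sets $F_w(Y)$, $w\in W$, whose members all meet a given set of diameter at most $\eta$ has a common point. Lemma~\ref{disp}(c) now yields, for every $P'$,
\begin{equation}\label{col}
\sum_{w\in W}\bar p_w\,\#\{P:F_w(P)\cap P'\neq\emptyset\}\le Ce^{k\beta N-\kappa N}\le Ce^{-\kappa N/2}.
\end{equation}
Each $F_w(P)$ meets at most one $P'$, and $\sum_w\bar p_w\le C$. By Jensen's inequality and \eqref{col},
$$
[S'u]^q\le C\delta^k\sum_P\sup_P(S'u)^q\le Ce^{-\kappa N/2}\delta^k\sum_{P'}\sup_{P'}u^q\le Ce^{-\kappa N/2}[u]^q .
$$
For the last step, take one ball of radius $\delta/2$ centred in each $P'$. These balls are disjoint, and $u^*\ge\sup_{P'}u$ on the ball of $P'$. This proves \eqref{gain}.

Cut the first $nN$ steps of the chain into $n$ blocks of length $N$. Call block $i\in\{0,\dots,n-1\}$ {\it regular} if $y_{iN}\in\Gamma_i$, $y_{(i+1)N}\in\Gamma_{i+1}$, and its word is in $W$. The probability that more than $\theta n$ block words are outside $W$ is at most $2^n\beta^{\theta n}\le e^{-n}$. Apart from this, the event in the statement has at most $3\theta n$ irregular blocks.

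Fix the set $J$ of irregular blocks. Its probability is at most $(T_0\cdots T_{n-1}1)(y_0)$. Here $T_i=S_N$ for $i\in J$, and otherwise $T_i$ is the operator $S'$ of the pair $(\Gamma_i,\Gamma_{i+1})$. By \eqref{loss} and \eqref{gain}, the sum over all $J$ with $\#J\le3\theta n$ is at most
$$
C\delta^{-k}\Big(2C\,M^{3\theta N}e^{-(1-3\theta)\kappa N/(2q)}\Big)^n .
$$
By \eqref{theta}, the bracket is less than $e^{-1}$ for large $N$.
\end{proof}

\medskip
{\bf Cancellation and proof of Theorem \ref{T1}}
\smallskip

Fix $|t|\ge t_0$ and $\zeta\in\mathbb C$ with $|\zeta|=1$. On functions on $Q$, consider
$$
\RR v=\sum_{h\in\GG}a_h\,v\circ h,\qquad a_h=\zeta^{|h|}p_he^{-it\tilde r_h},
$$
and let $a_w$ be the product of the $a_h$ along $w\in\GG_m$. Let $v_0\neq0$ be H\"older, and put $v_j=\RR^jv_0$. For $0<\epsilon\le1-2^{-\alpha}$, define
$$
U_0\equiv\|v_0\|^2,\qquad U_j=\max\big(|v_j|^2,(1-\epsilon)RU_{j-1}\big).
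$$
By induction and the Cauchy--Schwarz inequality,
\begin{equation}\label{U}
|v_j|^2\le U_j\le RU_{j-1},\qquad R^iU_{j-i}\le(1-\epsilon)^{-i}U_j .
\end{equation}
We have $U_j=(1-\epsilon)RU_{j-1}$ outside the {\it resonant set}
$$
\Omega_j=\{x\in Q:|v_j(x)|^2>(1-\epsilon)RU_{j-1}(x)\}.
$$

\begin{lemma}\label{res}{\bf (Resonant sets are thin)}
For every $\eta>0$ there are $m$ and $\epsilon$, independent of $t$, $\zeta$ and $v_0$, such that the projection of $\Omega_j$ to $Y$ is $(1/b,\eta)$-thin for all $j\ge m$.
\end{lemma}

\begin{proof}
For $x=(y,z)$ and $x'=(y',z')$ in $Q$, put $d_b(x,x')=b|y-y'|+|z-z'|$. Every $h\in\GG$ contracts $d_b$ by a factor $1/2$. Since $\tilde r_h$ depends only on $y$, we also have $|a_h(x)-a_h(x')|\le Cp_h(x)d_b(x,x')^\alpha$. Telescoping gives
\begin{align*}
v_j(x)-v_j(x')={}&\sum_{i=0}^{j-1}\sum_{w\in\GG_i}a_w(x')\sum_{h\in\GG}\big(a_h(wx)-a_h(wx')\big)v_{j-i-1}(hwx)\\
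&+\sum_{w\in\GG_j}a_w(x')\big(v_0(wx)-v_0(wx')\big).
\end{align*}
Now $|a_w(x')|\le Cp_w(x)$. Also $R^{i+1}|v_{j-i-1}|\le2^{\alpha(i+1)/2}U_j^{1/2}$ and $U_0\le2^{\alpha j}U_j$, by \eqref{U}. Summing a geometric series, we obtain
\begin{equation}\label{reg}
|v_j(x)-v_j(x')|\le C\,d_b(x,x')^\alpha\,U_j(x)^{1/2}\qquad(j\ge0).
\end{equation}

Take $m$ large and $w_0,\dots,w_k$ from Lemma~\ref{normal}(iv). Let $j\ge m$, and write $v=v_{j-m}$, $U=U_{j-m}$ and $e_w=a_w/p_w$. If $x\in\Omega_j$, then $|v_j(x)|^2>(1-\epsilon)^mR^mU(x)$ by \eqref{U}. Expanding the square,
\begin{multline*}
\sum_{w\in\GG_m}p_w(x)\Big(|e_w(x)v(wx)-v_j(x)|^2+\big(U-|v|^2\big)(wx)\Big)\\
=R^mU(x)-|v_j(x)|^2\le\big((1-\epsilon)^{-m}-1\big)|v_j(x)|^2 .
\end{multline*}
All terms are nonnegative, and $\inf p_{w_i}>0$. Let $o(1)$ denote quantities which tend to $0$ with $\epsilon$ for fixed $m$, uniformly in everything else. For small $\epsilon$ and $0\le i\le k$ we get
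\begin{equation}\label{align}
e_{w_i}(x)v(w_ix)=(1+o(1))v_j(x)\ne0,\qquad U(w_ix)\le2|v(w_ix)|^2 .
\end{equation}

Let $x,x'\in\Omega_j$ with $|y-y'|\le1/b$. Then $d_b(w_ix,w_ix')\le2^{1-m}$. By \eqref{reg} and \eqref{align}, $v(w_ix')=(1+O(2^{-\alpha m}))v(w_ix)$. Using \eqref{align} at both points,
$$
\frac{e_{w_i}(x')}{e_{w_i}(x)}=\big(1+O(2^{-\alpha m})+o(1)\big)\frac{v_j(x')}{v_j(x)} .
$$
Dividing by the same relation for $i=0$ gives
$$
e^{-it(\Theta_i(y')-\Theta_i(y))}=1+O(2^{-\alpha m})+o(1)\qquad(1\le i\le k).
$$
But $|t|\,|\Theta(y')-\Theta(y)|\le3/2<\pi$ and $|\Theta(y')-\Theta(y)|\ge|y-y'|/2$. As $b\le C|t|$, it follows that $b|y-y'|\le C2^{-\alpha m}+o(1)$. Choose first $m$, then $\epsilon$, to make this at most $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Take $N,\eta,\theta$ from Lemma~\ref{thin}, and then $m,\epsilon$ from Lemma~\ref{res}. Iterating the bound $U_j\le(1-\epsilon1_{Q\setminus\Omega_j})RU_{j-1}$ gives
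$$
|v_n(x)|^2\le U_n(x)\le\|v_0\|^2\;\EE_x(1-\epsilon)^{\#\{0\le j<n\,:\,x_j\notin\Omega_{n-j}\}} .
$$
For $n\ge m$, put $n'=\lfloor(n-m)/N\rfloor$. Apply Lemma~\ref{thin} with $\delta=1/b$ to the projections $\Gamma_i$ of $\Omega_{n-iN}$, $0\le i\le n'$. The expectation is at most $(1-\epsilon)^{\theta n'}+Cb^ke^{-n'}$. So there are $A_1$ and $\gamma_1<1$, independent of $t$ and $\zeta$, with
$$
\sup_Q|\RR^nv_0|\le b^{A_1}\gamma_1^n\|v_0\|\qquad(n\ge0).
$$

It remains to undo the inducing. Put $R(\zeta)=\sum_{j\ge0}\zeta^{j+1}\BB_t^j\AA_t$. On $Q$ we have $R(\zeta)^lf=e^{-it\varphi}\RR^l(e^{it\varphi}f)$. Moreover $\sup_X|R(\zeta)f|\le\sup_Q|f|$ and $\|e^{it\varphi}f\|\le Cb\|f\|$. Hence, for some $A_2$,
$$
\sup_X|R(\zeta)^lf|\le b^{A_2}\gamma_1^l\|f\|\qquad(|\zeta|=1,\ l\ge0).
$$
The part of $L_{it}^nf=(\AA_t+\BB_t)^nf$ coming from words with exactly $l$ letters $h_*$ is
$$
\sum_{j=0}^n\big(\text{coefficient of $\zeta^{n-j}$ in }R(\zeta)^l\BB_t^jf\big).
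$$
By \eqref{LY}, $\|\BB_t^jf\|\le Cb\|f\|$. By Cauchy's formula, this part is at most $C(n+1)b^{A_2+1}\gamma_1^l\|f\|$ in modulus. We use this bound for $l>c_*n/2$, where $c_*=\inf p_{h_*}$. The words with $l\le c_*n/2$ have exponentially small total weight, by comparison with a binomial variable of parameters $n$ and $c_*$. This proves \eqref{goal}, and Lemma~\ref{red} concludes.
\end{proof}

\section{Proofs of Corollary \ref{C2} and Theorem \ref{T3}}

\begin{proof}[Proof of Corollary \ref{C2}]
If $r=\varphi\circ T-\varphi+\mathrm{const}$, then $L_{it}$ is conjugate to a unimodular multiple of $L_0$, and the bound fails.

For the converse, call the manifold $V$, and choose a smooth metric in which $T$ expands by a factor $1/\rho>1$. Let $\pi:\widetilde V\to V$ be the universal cover. The inverse branches of $T$ lift to finitely many diffeomorphisms $h$ of $\widetilde V$. They are $\rho$-contractions, and the points $\pi h(x)$ are the preimages of $\pi x$. Let $X$ be a large open ball which they map into a smaller ball. Put $r_h=r\circ\pi\circ h$ and $g_h=g\circ\pi\circ h$. The map $f\mapsto f\circ\pi$ intertwines the transfer operators and preserves H\"older norms up to constants. Conditions \eqref{hyp}, {\it (V)} and {\it (V$'$)} hold, so only {\it (NI)} must be checked.

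The set $\Lambda$ is compact and $\pi\Lambda=V$. Countably many translates of $\Lambda$ therefore cover $\widetilde V$, and $\Lambda$ has interior by Baire's theorem. The space $E(x)$ is defined by the backward orbits of $\pi x$, so it descends to $V$.

Suppose that {\it (NI)} fails. Then $E$ vanishes at some point of $V$. Since $\varphi_{w\xi}-\varphi_{w\xi'}=(\varphi_\xi-\varphi_{\xi'})\circ w+\mathrm{const}$, it vanishes at all iterated preimages of that point. These are dense, so $E\equiv0$. Thus $D\varphi_\xi$ does not depend on $\xi$. It defines a continuous, locally exact form $\omega$ on $V$ with $T^*\omega=\omega+dr$.

Let $\Gamma$ be a smooth loop. For each $n$, some multiple $j\Gamma$ lifts under $T^n$ to a loop $\Gamma'$ of length at most $j\rho^n|\Gamma|$. Then $j\int_\Gamma\omega=\int_{\Gamma'}\omega$, so $|\int_\Gamma\omega|\le\rho^n|\Gamma|\sup|\omega|$. Hence $\omega=d\varphi$ is exact, and $r=\varphi\circ T-\varphi+\mathrm{const}$.
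\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Sufficiency is Theorem~\ref{T1} together with \eqref{Vexp}. Suppose now that the series diverges for every $\epsilon>0$.

{\it The enumeration.} The quantity $\sum\{g_a:g_a\ge e^\ell\lambda_a\}$ does not decay exponentially in $\ell$. So there are $\ell_j\to\infty$ and disjoint finite sets of indices $\CC_j$ with
$$
\pi_j:=\sum_{a\in\CC_j}g_a\ge e^{-\ell_j/j},\qquad\sum_{a\in\CC_j}\lambda_a\le e^{-\ell_j}.
$$
Enumerate the indices so that each $\CC_j$ is listed consecutively, and relabel accordingly. Let $h_a$ be the branch whose image is the $a$-th interval $I_a$. The intervals of $\CC_j$ fill an interval of length at most $e^{-\ell_j}$. Pick a point $x_j$ inside it. Then $x_j\to1$.

{\it A uniform bound.} Consider roofs equal to $r_0+c_a$ on $I_a$, where $(r_0,(c_a))$ lies in the Fr\'echet space $C^\infty[0,1]\times\ell^\infty$. Suppose $r_0>0$, with $r_0'=0$ on $I_1$ and $r_0'=1$ on $I_3$. Then the derivatives of $r_{h_1^{n-1}\circ h_3}$ and $r_{h_1^n}$ differ by $\lambda_3$, for every $n$. So positivity and {\it UNI} hold on a nonempty open set of roofs.

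Assume, for a contradiction, that each roof in this set satisfies the bound at $\sigma=0$ for some $(t_0,A,\gamma)$. For a fixed triple this is a closed condition. By Baire's theorem, one triple works for some roof $r$ and all its perturbations which are small in $C^l\times\ell^\infty$, for some $l\ge1$. Fix $\gamma<\gamma'<1$, and fix $a_0$ with $G:=\sum_{a\le a_0}g_a>\gamma'$. Let $D$ be a large constant and let $j\to\infty$. Put
$$
t=e^{\ell_j/D},\qquad N=\lfloor(\log t)/D\rfloor .
$$
The constants $C$ below do not depend on $D$ or $j$.

{\it Aligning phases.} Let $J$ be the open interval to the right of $I_{a_0}$. For large $j$, the point $x_j$ lies in its right half. Let $w$ range over the words of length $1,\dots,N$ in the letters $a\le a_0$. The intervals $w(J)$ are disjoint and have length at least $e^{-CN}$. So the points $w(x_j)$ are $e^{-CN}/2$-separated.

By adding to $r_0$ disjoint bumps of height at most $\pi/t$, we arrange that $t\,r(w(x_j))\in2\pi\integer$ for all these $w$. The $C^l$ size of this change is at most $Ce^{ClN}/t$, which tends to $0$ if $D$ is large. Next we move each $c_a$, $a\in\CC_j$, by at most $\pi/t$ so that $t(r_0(x_j)+c_a)\in2\pi\integer$.

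Write $L_{it}=\BB+\AA+\AA'$ for the new roof. The three terms come from the indices $a\le a_0$, the indices in $\CC_j$, and the others. Then $\BB^N1(x_j)=G^N$. Further changes of the $c_a$ by at most $\pi/t$ multiply $\AA$ and $\AA'$ by arbitrary unimodular numbers. By the maximum principle in these two variables,
$$
\|(\BB+z\AA)^n\|_{\alpha,t}\le\gamma^n\qquad\text{for }|z|\le1,\quad n=\lceil A\log(2+t)\rceil .
$$

{\it A rank one model.} Let $\AA_1f$ be the constant function $\pi_jf(x_j)$. For $a\in\CC_j$, the image of $h_a$ is within $e^{-\ell_j}$ of $x_j$, and $h_a'\le e^{-\ell_j}$. Therefore
$$
\|\AA-\AA_1\|_{\alpha,t}\le Cte^{-\alpha\ell_j}=Ct^{1-\alpha D}.
$$
All these operators have norm at most $C$. So replacing $\AA$ by $\AA_1$ changes the $n$-th power above by at most $nC^nt^{1-\alpha D}$. For large $D$ this is less than $\gamma'^n-\gamma^n$. Thus $\BB+z\AA_1$ has spectral radius at most $\gamma'$ whenever $|z|\le1$.

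For $|\zeta|<1/\gamma'$, put
$$
\Phi(\zeta)=\zeta\pi_j\big((\Id-\zeta\BB)^{-1}1\big)(x_j)=\sum_{i\ge0}\zeta^{i+1}\pi_j\,\BB^i1(x_j).
$$
If $z\Phi(\zeta)=1$ with $|z|\le1$, then $(\Id-\zeta\BB)^{-1}1$ lies in the kernel of $\Id-\zeta(\BB+z\AA_1)$, which is invertible. Hence $|\Phi|<1$, and Cauchy's estimate gives $\pi_jG^N\le\gamma'^{N+1}$. But $\pi_j\ge e^{-D^2(N+1)/j}$ and $G>\gamma'$. As $j$ and $N$ tend to infinity, this is a contradiction.
\end{proof}

\end{document}
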